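# The Euler characteristic heuristic is an upper bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tail of the maximum of a smooth Gaussian field is routinely approximated by the expected Euler characteristic of its excursion set. In dimension two and higher, the known justifications are asymptotic. We prove that on a convex search region in any dimension, the standard formula is a non-asymptotic upper bound, with no error term. The bound holds for every centered unit-variance Gaussian field with Lipschitz increments, at every level beyond the last zero of the top Euler characteristic density. This threshold is optimal. It is 0 in the plane and 1 in three dimensions.

## 1. Introduction

Let $\varphi$ and $\Psi$ be the standard normal density and upper tail. Let $H_j$ be the monic Hermite polynomials for $\varphi$, and let $\zeta_j$ be the largest zero of $H_j$. Thus $\zeta_1=0$, $\zeta_2=1$ and $\zeta_3=\sqrt3$. For a nonempty compact convex $K\subset\mathbb R^N$ with intrinsic volumes $V_j(K)$, put
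$$
\mathrm{EC}_K(u)=\sum_{j=0}^N V_j(K)\rho_j(u),\qquad \rho_0=\Psi,\quad \rho_j=(2\pi)^{-j/2}H_{j-1}\varphi .
$$
For a suitably regular centered Gaussian field with unit variance and $\operatorname{Cov}\nabla X=I$, this is the expected Euler characteristic of $\{t\in K:X(t)\ge u\}$ [1].

Random field inference, as in Taylor and Worsley [12], rests on the approximation $\mathbb P(\max_K X>u)\approx \mathrm{EC}_K(u)$. Its purpose is to control the false positive rate. That requires an inequality, valid at the level actually used. We prove this inequality.

**Theorem.** *Let $N\ge2$ and let $K\subset\mathbb R^N$ be nonempty, compact and convex. Let $X$ be a continuous centered Gaussian field on $K$ with*
$$
\mathbb E X(t)^2=1,\qquad \mathbb E\,(X(s)-X(t))^2\le |s-t|^2 . \tag{1}
$$
*Then*
$$
\mathbb P\Big(\max_K X>u\Big)\le \mathrm{EC}_K(u)\qquad\text{for every } u\ge\zeta_{N-1}. \tag{2}
$$

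The increment condition holds whenever $\operatorname{Cov}\nabla X\preceq I$, by integration along segments. So the theorem covers all unit Gaussian random fields in the sense of [12]. After a linear change of coordinates it covers every mean-square differentiable stationary field. No second derivatives are assumed.

For $N=3$ and all $u\ge1$, the theorem reads
$$
\mathbb P\Big(\max_K X>u\Big)\le \Psi(u)+e^{-u^2/2}\left[\frac{V_1}{2\pi}+\frac{V_2\,u}{(2\pi)^{3/2}}+\frac{V_3\,(u^2-1)}{(2\pi)^2}\right].
$$
In general, if $0<\alpha\le\Psi(\zeta_{N-1})$, the largest solution of $\mathrm{EC}_K(u)=\alpha$ is at least $\zeta_{N-1}$. Thresholding there has familywise error at most $\alpha$. In three dimensions this covers every $\alpha\le0.158$, whatever the size of $K$.

### Previous results

* For $N=1$, inequality (2) is Rice's upcrossing bound. Its geometric counterpart is Naiman's inequality for tubes about curves [7, 10].
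* Taylor, Takemura and Adler [11] proved, under regularity assumptions, that the two sides of (2) differ by $O(e^{-\beta u^2/2})$ for some $\beta>1$ as $u\to\infty$. The constants depend on the field, and the estimate gives no sign.
* Azaïs and Wschebor [3] obtained an upper bound at all levels by putting an absolute value on the Hessian determinant. It is explicit for isotropic fields on polyhedra, and has extra terms involving fourth spectral moments. After their Corollary 1 they note that it is not known whether the Euler characteristic expression also gives an upper bound.
* Mercadier [8] and Azaïs and Pham [2] obtained sharper bounds in low dimensions. For stationary planar fields, the bound of [2] is (2) with the factor $u$ in $\rho_2$ replaced by $u+c\varphi(u/c)-u\Psi(u/c)$, where $c^2=\operatorname{Var}\partial_1^2X-1$. This factor exceeds $u$ and diverges as $c\to\infty$. Their three-dimensional bound has similar extra terms and assumes partial isotropy.
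* Mourtada's contraction principle for the Wills functional [9] gives the analogue of (2) for exponential moments of the maximum. That does not compare tail probabilities.

The theorem settles the tail-probability form of the Azaïs–Wschebor question for stationary fields on convex sets, in every dimension.

### Sharpness and scope

The threshold cannot be lowered. Just below $\zeta_{N-1}$ we have $\rho_N<0$, so $\mathrm{EC}_K<0$ for a large ball. No single coefficient in (2) can be decreased, by [11] applied to the covariance $e^{-|s-t|^2/2}$ on a ball. Convexity cannot simply be dropped, since for a very small annulus the formula is less than $\Psi(u)$.

The theorem concerns Gaussian fields. I do not prove its analogue for the $\chi^2$, $t$, $F$, Hotelling or Roy fields of [12], or for the formula with a curved metric.

### Idea of the proof

We replace the level $u$ by a function $f$, and let $\mathcal E(f)$ be the corresponding Euler characteristic formula. We then reveal $X$ in small independent pieces and subtract each piece from the level.

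The first variation of $\mathcal E$ is a Monge–Ampère type operator, elliptic on a convex set of *admissible* levels. On that set $\mathcal E$ is nonnegative and decreasing, and revealing a piece of $X$ does not increase it on average, to leading order. The noise can push the level out of the admissible set. The main step, Proposition 6, shows that while $\mathcal E<1$ we can restore admissibility by *lowering* the level *without increasing* $\mathcal E$. This produces a supermartingale that bounds the crossing probability.

The treatment of envelopes borrows the translation argument of Bedford and Taylor [4], and the idea of differentiating an energy along envelopes from Berman and Boucksom [5]. Lemma 4 uses the classical Alexandrov–Bakelman–Pucci contact set.

## 2. A hyperbolic polynomial

Let $\eta$ be standard normal. For a real symmetric $N\times N$ matrix $A$, define
$$
Q(A)=\mathbb E\det(A+i\eta I),\qquad Q'(A)=\mathbb E\operatorname{cof}(A+i\eta I).
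$$
Both are real, and $Q'$ is the gradient of $Q$. If $e_k$ is the $k$th elementary symmetric function of the eigenvalues, then
$$
Q(A+xI)=\sum_{k=0}^N e_k(A)H_{N-k}(x). \tag{3}
$$
We use the same notation for smaller matrices.

**Lemma 1.**

(a) *The roots of $x\mapsto Q(A+xI)$ are real and at least $2/\sqrt N$ apart. Denote the largest by $d(A)$.*

(b) *The function $d$ is convex, and $d(A+B)\le d(A)$ for $B\succeq0$. Also $d(A+xI)=d(A)-x$ and $d(0)=\zeta_N$.*

(c) *If $d(A)\le0$, then every compression $\hat A$ of $A$ to a subspace has $d(\hat A)\le0$. Moreover $A\succeq0$, $Q(A)\ge0$ and $Q'(A)\succeq0$.*

(d) *Put $\gamma=\sqrt{2/N}$. Then $\zeta_N-\zeta_{N-1}\le\gamma$. There is $\kappa=\kappa(N)>0$ such that $Q(A)\le-\kappa\, d(A)$ whenever $0\le d(A)\le\gamma$.*

*Proof.* (a) By continuity we may assume that $A$ has simple eigenvalues. The polynomial $p_s(x)=\mathbb E\det(A+(x+i\sqrt s\,\eta)I)$ solves $\partial_sp=-p''/2$. While its roots $x_1<\dots<x_N$ remain simple, they obey the classical equations $\dot x_i=\sum_{j\ne i}(x_i-x_j)^{-1}$. If $g=x_{i+1}-x_i$ is a smallest gap, then
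$$
\dot g=\frac2g-\sum_{j\ne i,i+1}\frac{g}{(x_{i+1}-x_j)(x_i-x_j)}
\ge\frac2g-\frac2g\sum_{k=1}^{N-1}\frac1{k(k+1)}=\frac{2}{Ng}.
$$
So the roots never collide, and at $s=1$ the squared minimal gap is at least $4/N$.

(b) Gårding's theorem [6] states the following. If $q$ is a real homogeneous polynomial, $q(e)\ne0$, and $x\mapsto q(v+xe)$ has only real roots for every $v$, then the largest root is a sublinear function of $v$. By (a) and scaling, this applies to $q(A,s)=\mathbb E\det(A+is\eta I)$ with $e=(I,0)$. It gives convexity of $d$. Writing $(A+B,1)=(A,1)+(B,0)$ gives $d(A+B)\le d(A)-\lambda_{\min}(B)$. The other assertions are immediate.

(c) Clearly $Q(A)\ge0$. Let $e$ be a unit vector and $\hat A$ the compression to $e^\perp$. By (b), for all $x,s>0$,
$$
0<Q(A+xI+s\,ee^{\mathsf T})=Q(A+xI)+s\,Q(\hat A+xI).
$$
Hence $Q(\hat A+xI)\ge0$ for all $x>0$. The roots are simple, so $d(\hat A)\le0$. In particular $e^{\mathsf T}Q'(A)e=Q(\hat A)\ge0$. Iterating gives the claim for all compressions, and the one-dimensional ones give $A\succeq0$.

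(d) Let $x_j$ be the zeros of $H_N$ and put $b_j=1/(\zeta_{N-1}-x_j)$. From $H_N'=NH_{N-1}$ and $H_N''=xH_N'-NH_N$ we get $\sum b_j=0$ and $\sum b_j^2=N$. Exactly one $b_j$ is negative, namely $-1/(\zeta_N-\zeta_{N-1})$. Therefore $N\le2(\zeta_N-\zeta_{N-1})^{-2}$.

Finally, if $0\le d(A)\le\gamma$, then by (a) all other roots of $Q(A+xI)$ are at most $-(2-\sqrt2)/\sqrt N$. Factor the polynomial and set $x=0$. ∎

## 3. The Euler characteristic of a variable level

Let $T$ be the flat torus obtained from the cube $[-L,L]^N$. The boundary of the cube will be called *the faces*. Unlabelled integrals are over $T$.

A function $y$ on $T$ is *semiconvex* if $y+C|t|^2$ is convex on $\mathbb R^N$ for some $C$. By Alexandrov's theorem it has a second-order Taylor expansion almost everywhere. Its distributional Hessian is $\nabla^2y\,dt$ plus a positive semidefinite singular measure. Put
$$
A_y=\nabla^2y+yI,\qquad D[y]=d(A_y)=d(\nabla^2y)-y .
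$$
Inequalities involving Hessians are understood almost everywhere. Call $y$ **admissible** if it is semiconvex and $D[y]\le0$. We use three elementary facts.

**(F1)** $D[y]$ is convex in $y$, and $D[y+x]=D[y]-x$ for constants $x$. On $\{y_1\ge y_2\}$ we have $D[\max(y_1,y_2)]\le D[y_1]$, because the maximum touches $y_1$ from above there.

**(F2)** Suppose $y$ is semiconvex, $g$ is continuous, and $d(\nabla^2y)\le g$. Then $\nabla^2y\succeq-gI$ as distributions, by Lemma 1(c). By Jensen's inequality and Lemma 1(b), the inequality $d(\nabla^2y)\le g$ survives mollification of $y$ and $g$. It also survives uniform limits of $y$ and $g$: mollify, pass to the limit, and shrink the mollifier.

**(F3)** Call a family in $C^{1,1}(T)$ *controlled* if $|f|\le B$ and $\nabla^2f\succeq-BI$ for a common $B$. Then $\|\nabla f\|_\infty$ and the $L^1$ norms of all minors of $\nabla^2f$ are bounded in terms of $B,L,N$. For the minors, note that
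$$\int\det(\nabla^2f+(B+1)I)=(B+1)^N|T|,$$
and that every minor of a matrix $\succeq I$ is bounded in absolute value by its determinant.

For $f\in C^{1,1}(T)$ define
$$
w_f=(2\pi)^{-N/2}e^{-|\nabla f|^2/2}\varphi(f),\qquad \mu_f=w_f\,Q(A_f),\qquad
\mathcal E(f)=\int_0^\infty\!\!\int\mu_{f+x}\,dt\,dx .
$$
In dimension zero, $\mu_f=\varphi(f)$ and $\mathcal E(f)=\Psi(f)$. The quantity $\mathcal E(f)$ is the Kac–Rice expression for the expected Euler characteristic above $f$, but we will not need this interpretation.

**Lemma 2.** *For $f,v\in C^{1,1}(T)$, with $Q'=Q'(A_f)$,*
$$
\partial_s\mathcal E(f+sv)\big|_{s=0}=-\int v\mu_f, \tag{4}
$$
$$
\partial_s^2\mathcal E(f+sv)\big|_{s=0}=\int w_f\big(Q'\nabla v\cdot\nabla v-v^2\operatorname{tr}Q'\big)+\int fv^2\mu_f . \tag{5}
$$
*Let $\hat\mu_f$ be the $(N-1)$-dimensional version of $\mu$, computed on each slice $\{t_N=\text{const}\}$. Let $\psi(p)=\mathbb E(\eta-p)_+=\varphi(p)-p\Psi(p)$. Then*
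$$
\mathcal E(f)=\int\psi(\partial_Nf)\,\hat\mu_f . \tag{6}
$$

*Proof.* We may assume $f$ and $v$ are smooth, since under mollification their Hessians converge boundedly almost everywhere. Write $\partial_x$ for the derivative under $f\mapsto f+x$.

The identity $\operatorname{cof}(B)B=\det(B)I$ for symmetric $B$, with Gaussian integration by parts in $\eta$, gives $Q'A_f-\partial_xQ'=QI$. The cofactor matrix of a Hessian is divergence free, so $\operatorname{div}Q'=(\partial_xQ')\nabla f$. Also $\nabla w_f=-w_fA_f\nabla f$. Together these give $\operatorname{div}(w_fQ')=-\mu_f\nabla f$. Differentiating the definition of $\mu$ now yields
$$
\partial_s\mu_{f+sv}\big|_{s=0}=\operatorname{div}(w_fQ'\nabla v)+k_fv,\qquad k_f:=\partial_x\mu_f=w_f\operatorname{tr}Q'-f\mu_f. \tag{7}
$$
Apply (7) at $f+x$ and integrate in $t$ and $x$ to get (4). Then (4) and (7) give (5).

For (6), put $p=\partial_Nf$ and mark objects on slices with a hat. Expand the determinant along its last row and column, and integrate by parts in $\eta$:
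$$
Q(A_f)=(\partial_Np+f)\hat Q-\operatorname{tr}\hat Q'-\hat Q'\hat\nabla p\cdot\hat\nabla p .
$$
Thus
$$\mu_f=\varphi(p)\big[\hat\mu\,\partial_Np-\hat k-\hat w\hat Q'\hat\nabla p\cdot\hat\nabla p\big].$$
Integration by parts and (7) on the slices give
$$
\int\varphi(p)\hat\mu\,\partial_Np=\int\Psi(p)\,\partial_N\hat\mu=\int\big[\varphi(p)\hat w\hat Q'\hat\nabla p\cdot\hat\nabla p+p\Psi(p)\hat k\big].
$$
Hence $\int\mu_f=-\int\psi(p)\,\partial_x\hat\mu_f$. Apply this to $f+x$ and integrate over $x>0$. ∎

Lemma 2 has two consequences that we use throughout.

* On admissible $C^{1,1}$ functions, $\mathcal E$ is nonnegative and nonincreasing. Indeed, these functions form a convex set on which $\mu\ge0$.
* On a controlled family, $\mathcal E$ is bounded and is Lipschitz for the sup norm. Also $\|\mu_{f+x}-\mu_f\|_{L^1}\le C|x|$ for $|x|\le1$.

**Lemma 3.** *If $z\in C^{1,1}$ is admissible and $z\ge\Lambda>\zeta_N$ on the faces, then*
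$$
\mathcal E(z)\ge\Psi(\min z)-\sum_{j<N}(2L)^j\rho_j(\Lambda).
$$

*Proof.* By mollification we may assume $z$ is smooth. Its slices are admissible by Lemma 1(c). Let $E(a)$ be the $(N-1)$-dimensional functional of $z(\cdot,a)$. By (4), $E'(a)$ is the integral of $-\partial_Nz\,\hat\mu_z$ over the slice. Since $\psi(p)\ge\max(-p,0)$, formula (6) gives, for every $a$,
$$
\mathcal E(z)\ge\int_{-L}^L(E')_+\ge E(a)-E(-L).
$$
Comparison with the admissible constant $\Lambda$ gives $E(-L)\le(2L)^{N-1}\rho_{N-1}(\Lambda)$. Choose the slice through a minimum point of $z$, and repeat down to dimension zero. ∎

**Lemma 4.** *Given $L$ and $m$, there are $\Lambda_0>\zeta_N$ and $c_0>0$ with the following property. If $z\in C^{1,1}$ is admissible, $-m\le\min z\le\zeta_N+1$, and $z>\Lambda_0$ on the faces, then*
$$\int_{\{z\le\Lambda_0\}}\mu_z\ge c_0.$$

*Proof.* Take $R\ge1$ and put $\Lambda_0=\zeta_N+1+2\sqrt N LR$. Let $S$ be the compact set of points that minimize $z(t)-p\cdot t$ over the cube for some $|p|\le R$. On $S$ we have $z\le\Lambda_0$, so $S$ avoids the faces. Thus $\nabla z$ maps $S$ onto the ball $B_R$, and $\nabla^2z\succeq0$ on $S$. Moreover $\nabla z$ is monotone on $S$, so $t\mapsto\nabla z(t)+t$ is injective there. The area formula gives
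$$
\int_S\det\nabla^2z\ge|B_R|,\qquad \int_S\det(\nabla^2z+I)\le\big|B_R+[-L,L]^N\big|.
$$
Subtracting, $\sum_{k<N}\int_Se_k(\nabla^2z)\le CR^{N-1}$. Each $H_j$ is bounded below on $[-m,\infty)$. So (3) gives
$$\int_SQ(A_z)\ge|B_R|-C'R^{N-1},$$
with $C'=C'(m,L,N)$. Fix $R$ so that the right side is at least 1. The weight $w_z$ is bounded below on $S$, and $Q(A_z)\ge0$ everywhere. ∎

## 4. Lowering a level without increasing $\mathcal E$

Let $f\in C^{1,1}(T)$ and $b\in\{0,2\}$. Call a semiconvex function $y$ an *$a$-competitor* if
$$
y\le f,\qquad D[y]\le a+b(f-y).
$$
Let $y_a$ be the pointwise supremum of all $a$-competitors.

**Lemma 5.** *Let $0\le a_0\le a_1$ and $D[f]\le a_1$. Assume that*

(i) *for some $\varepsilon>0$ there is an $(a_0-\varepsilon)$-competitor $y_*\le f-\varepsilon$;*

(ii) *$a+b(f-y_a)\le\gamma$ for all $a\in[a_0,a_1]$.*

*Then for $a\in[a_0,a_1]$ the function $y_a$ is a $C^{1,1}$ $a$-competitor. It depends continuously on $a$ in the sup norm, $y_{a_1}=f$, and*
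$$
\mathcal E(y_a)\le\mathcal E(f)-c\,b\int(f-y_a)^2. \tag{8}
$$
*Here $c>0$ depends only on $N$, $L$ and a bound for $|f|$ and $|y_a|$.*

*Proof.* **Existence.** The $a$-competitors above $y_*$ are closed under maxima. They are uniformly bounded and uniformly semiconvex, hence equicontinuous. So $y_a$ is a uniform limit of competitors, and is itself a competitor by (F2). Clearly $y_{a_1}=f$.

The constraints are jointly convex in $(y,a)$. Hence $a\mapsto y_a(t)$ is concave and nondecreasing on $[a_0-\varepsilon,\infty)$. It lies between $y_*(t)$ and $f(t)$, so it is Lipschitz on $[a_0,a_1]$, uniformly in $t$.

**Regularity.** Choose $C_f>0$ with $\frac12(f(t+h)+f(t-h))\le f(t)+C_f|h|^2$. The average $\bar y=\frac12(y_a(\cdot+h)+y_a(\cdot-h))$ violates each constraint by at most $2C_f|h|^2$. For small $h$ put $\theta=2C_f|h|^2/\varepsilon$. Then $(1-\theta)\bar y+\theta y_*$ is an $a$-competitor, so
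$$
\bar y-y_a\le\theta(\bar y-y_*)\le C|h|^2 .
$$
Thus $y_a$ is semiconcave as well as semiconvex. It is therefore bounded in $C^{1,1}$, uniformly in $a$.

**The equation off the contact set.** We claim that
$$
D[y_a]=a+b(f-y_a)\quad\text{a.e. on }\{y_a<f\}. \tag{9}
$$
Suppose the inequality is strict at a point $t_0$ of this set where $y_a$ has a second-order Taylor polynomial $q$. Consider
$$q(t)-\beta|t-t_0|^2+\beta s^2/4\qquad\text{on }|t-t_0|\le s.$$
For small $\beta>0$, and then small $s>0$, this function satisfies both constraints on the ball. It lies below $y_a$ near the boundary sphere and above $y_a$ at $t_0$. Taking its maximum with $y_a$ on the ball gives a larger competitor, a contradiction.

**The derivative in $a$.** Put $v_h=y_{a+h}-y_a$. By concavity, as $h\downarrow0$ the quotient $v_h/h$ converges boundedly, hence in $L^1$, to a function $\dot y_a\ge0$. This function vanishes where $y_a=f$. The $C^{1,1}$ bound also gives $v_h\to0$ in $C^1$.

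For $0\le\theta\le1$ the functions $\mu_{y_a+\theta v_h}$ are uniformly bounded. Testing (7) against smooth functions shows that they converge weak-$*$ to $\mu_{y_a}$. Therefore, by (4),
$$
\frac{\mathcal E(y_{a+h})-\mathcal E(y_a)}h=-\int_0^1\!\!\int\frac{v_h}h\,\mu_{y_a+\theta v_h}\,dt\,d\theta\ \longrightarrow\ -\int\dot y_a\,\mu_{y_a}.
$$
By (9), (ii) and Lemma 1(d), the limit is at least $\kappa b\int w_{y_a}\dot y_a(f-y_a)$. Since $D[y_a]\le\gamma$, facts (F2) and (F3) bound the weight below in terms of the sup norm. Integrating the derivative of the Lipschitz function $a\mapsto\mathcal E(y_a)$ from $a$ to $a_1$ gives (8). ∎

## 5. Restoring admissibility

Hypothesis (i) is a real restriction, because a nearly admissible function need not have any admissible minorant. We now show that this obstruction occurs only when $\mathcal E$ is close to 1 or larger.

Fix $R_0\ge5$, $L=2R_0$ and $\delta\in(0,1/10)$. Choose $m\ge2$ with $\Psi(1-m)\ge1-\delta$, and take $\Lambda_0$ from Lemma 4. For large $\Lambda$, define the semiconvex barrier
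$$
\ell(t)=\zeta_N+\Lambda\sin\vartheta(t),
$$
where $\vartheta(t)$ is $|t|-R_0$ truncated to the interval $[-1,\pi/2]$. On the faces, $\ell\ge\Lambda$.

Where $-1<\vartheta<\pi/2$, the matrix $A_\ell$ has radial eigenvalue $\zeta_N$ and tangential eigenvalues $\zeta_N+\Lambda(\sin\vartheta+|t|^{-1}\cos\vartheta)$. Where $\vartheta=\pi/2$, it equals $(\zeta_N+\Lambda)I$. On $\{\ell\ge-m-2\}$ we have $\sin\vartheta\ge-(m+2+\zeta_N)/\Lambda$. We can therefore fix $\Lambda\ge\Lambda_0+1$ so large that
$$
D[\ell]\le0\ \text{ and }\ |t|>R_0-1\quad\text{on }\{\ell\ge-m-2\}, \tag{10}
$$
and so that the sum in Lemma 3 is at most $\delta$.

Given a constant $F\ge\Lambda+\zeta_N+2$, let
$$
\mathcal C_r=\{f\in C^{1,1}(T):\ \max(\ell,-m)\le f\le F,\ D[f]\le r\}.
$$
For $0\le r\le1$ this is a convex controlled family. Call a member *good* if $\mathcal E(f)<1-3\delta$. There is $r_1\in(0,1/2]$ such that
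$$
\text{every good }f\in\mathcal C_{r_1}\text{ has }\min f>-m+\tfrac12 . \tag{11}
$$
Indeed, if $\min f\le-m+\frac12$, Lemma 3 gives $\mathcal E(f+r_1)\ge1-2\delta$. Hence $\mathcal E(f)\ge1-2\delta-Cr_1$, and it suffices to take $Cr_1\le\delta$.

**Proposition 6.** *There is $r>0$, depending on the constants above, including $F$, with the following property. For every good $f\in\mathcal C_r$ and every $\varepsilon>0$ there is a smooth admissible $z$ with*
$$
-m<z<f+\varepsilon,\qquad \mathcal E(z)<\mathcal E(f)+\varepsilon .
$$

*Proof.* Take $4r\le\min(r_1,\gamma)$. One further smallness condition appears in Step 1 below.

**Lemma 5 preserves the good class.** Suppose Lemma 5 is applied to a good $f\in\mathcal C_{4r}$, with $a+b(f-y_a)\le4r$ throughout. We show that every $y_a$ is a good member of $\mathcal C_{4r}$.

If $y_a\ge-m$, then $\max(y_a,\ell)$ is an $a$-competitor by (10), so $y_a\ge\ell$. Then (8) and (11) give $\min y_a>-m+\frac12$. Thus the continuous function $a\mapsto\min y_a$ avoids $[-m,-m+\frac12]$. It lies above that interval at $a_1$, hence for all $a$.

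**Reduction to a claim about slack.** Define
$$
\operatorname{sl}(f)=\sup\{s\in\mathbb R:\ \text{some admissible } y\text{ satisfies } y\le f-s\}.
$$
This is finite, since by Jensen's inequality an admissible function has mean at least $\zeta_N$. It is nondecreasing in $f$ and 1-Lipschitz for the sup norm. The constant $\zeta_N$ and the function $f+\operatorname{ess\,sup}D[f]$ are admissible, so
$$
\operatorname{sl}(f)\ge\min f-\zeta_N,\qquad \operatorname{sl}(f)\ge-\operatorname{ess\,sup}D[f]. \tag{12}
$$

We claim that $\operatorname{sl}(f)\ge0$ for every good $f\in\mathcal C_r$.

The claim implies the proposition. Given a small $a_0>0$, choose an admissible $y\le f+a_0/4$. Apply Lemma 5 with $b=0$, $a_1=r$ and $y_*=y-a_0/2$. Then $y_{a_0}+a_0$ is admissible and lies between $-m+\frac12$ and $f+a_0$. Its $\mathcal E$-value is at most $\mathcal E(f)+Ca_0$. Mollify it.

**Proof of the claim.** Suppose a good $f\in\mathcal C_r$ has $\operatorname{sl}(f)=-r_0<0$. By (12), $r_0\le r$. Let $\mathcal G$ be the nonempty set of good $g\in\mathcal C_{4r}$ with $\operatorname{sl}(g)\le-r_0$. From any $g\in\mathcal G$ we construct another member whose $\mathcal E$-value is smaller by a fixed positive amount. This is impossible, because $\mathcal E$ is bounded on $\mathcal C_{4r}$.

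*Step 1: raise the level.* Put $g^\theta=(1-\theta)g+\theta F\in\mathcal C_{4r}$. Since $\operatorname{sl}(F)>0$, there is a first $\theta_1\in[0,1)$ with $\operatorname{sl}(g^{\theta_1})=-r_0$. For $\theta\le\theta_1$, (12) gives $\min g^\theta<\zeta_N$. So Lemma 4 applies to $z=g^\theta+4r$. We have $F-g^\theta\ge0$ everywhere, and $F-g^\theta\ge1$ on $\{z\le\Lambda_0\}$. Hence
$$
-(1-\theta)\frac{d}{d\theta}\mathcal E(g^\theta)=\int(F-g^\theta)\mu_{g^\theta}\ge\int(F-g^\theta)\mu_z-Cr\ge c_0-Cr .
$$
We require $r$ to be so small that $Cr<c_0$. Then $g_1=g^{\theta_1}$ belongs to $\mathcal G$, with $\mathcal E(g_1)\le\mathcal E(g)$ and $\operatorname{sl}(g_1)=-r_0$.

*Step 2: reduce $D$.* Choose an admissible $y\le g_1+\frac54r_0$. Apply Lemma 5 to $g_1$ with $b=0$, $a_0=2r_0$, $a_1=4r$ and $y_*=y-\frac32r_0$. We obtain $g_2\le g_1$ in $\mathcal G$, with $D[g_2]\le2r_0$ and $\mathcal E(g_2)\le\mathcal E(g_1)$.

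*Step 3: gain a fixed amount.* Apply Lemma 5 to $g_2$ with $b=2$, $a_0=0$ and $a_1=2r_0$. For every $a\le2r_0$, the function $g_2-(2r_0-a)$ is an $a$-competitor. Taking $a=-1$ verifies (i). For $a\ge0$ we get $a+2(g_2-y_a)\le4r_0-a\le4r$, which verifies (ii).

Thus $g_3=y_0\le g_2$ belongs to $\mathcal G$. By (12),
$$
r_0\le\operatorname{ess\,sup}D[g_3]\le2\max(g_2-g_3).
$$
Members of $\mathcal C_{4r}$ are uniformly Lipschitz, so $\int(g_2-g_3)^2$ is bounded below by a positive constant independent of $g$. By (8), $\mathcal E(g_3)\le\mathcal E(g)-c'$, with $c'>0$ independent of $g$. This is the required contradiction. ∎

## 6. The supermartingale

For continuous $f$ on $T$, define
$$
U(f)=\min\Big(1-4\delta,\ \inf\{\mathcal E(z):\ z\text{ smooth and admissible},\ -m<z<f\}\Big),
$$
with $\inf\emptyset=\infty$. Then $0\le U\le1$, and $U$ is upper semicontinuous, hence measurable. It does not depend on $F$.

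**Proposition 7.** *Let $X$ be a smooth centered Gaussian field on $T$ with unit variance and $\operatorname{Cov}\nabla X\preceq I$. Choose $M$ with $\mathbb P(\|X\|_\infty>M)\le\delta/2$. Suppose $f_0$ is continuous and*
$$
f_0\ge M+\Lambda+\zeta_N+3\quad\text{on }\{|t|\ge R_0-1\}. \tag{13}
$$
*Then $\mathbb P(X>f_0\text{ somewhere})\le U(f_0)+5\delta$.*

*Proof.* Fix $\sigma\in(0,1)$. Put $F=1+(\max f_0+M)/\sigma$, and take $r$ from Proposition 6. Constants below may depend on $\sigma$, but not on $f$ or $h$.

**One step.** Suppose $f$ is continuous and
$$
f\le F-1,\qquad f\ge\ell+3\ \text{ on }\{|t|\ge R_0-1\}. \tag{14}
$$
We show that for all sufficiently small $h>0$, uniformly in $f$,
$$
\mathbb E\,U(f^+)\le U(f)+Ch^{3/2},\qquad f^+:=\frac{f-\sqrt h\,X}{\sqrt{1-h}}. \tag{15}
$$
This is trivial if $U(f)=1-4\delta$. Otherwise take a nearly optimal $z$ in the definition of $U(f)$, with $\mathcal E(z)<1-4\delta$.

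We may assume $z\ge\ell+1$. Indeed, by (10) and (14), the function $\max(z,\ell+2)$ is admissible and strictly below $f$. Its mollifications lie above those of $z$, so their $\mathcal E$-values are no larger. By (11) we then also have $z>-m+\frac12$.

Put $\tilde z=z/\sqrt{1-h}$. This is admissible, because $A_z\succeq0$ implies $A_{\tilde z}\succeq A_z$. Put $s=\sqrt{h/(1-h)}$ and $g=\tilde z-sX$, so that $g<f^+$.

Let $\Omega=\{\|X\|_{C^2}\le h^{-1/4}\}$. By Fernique's theorem $\|X\|_{C^2}$ has all moments, so $\mathbb P(\Omega^c)=O(h^2)$. On $\Omega$ we have $\|g-z\|_\infty\le Ch^{1/4}$ and $D[g]\le Ch^{1/4}$. Hence, for small $h$, $g$ is a good member of $\mathcal C_r$. Proposition 6, with $\varepsilon\downarrow0$, gives
$$U(f^+)\le\mathcal E(g)\quad\text{on }\Omega.$$

Expand $\mathcal E(\tilde z-sX)$ to second order in $s$. By (F3), the remainder on $\Omega$ is at most $Cs^3\|X\|_{C^2}^3$. The linear term has zero mean on $\Omega$, by symmetry. Since $\mathbb EX^2=1$, $\operatorname{Cov}\nabla X\preceq I$ and $Q'(A_{\tilde z})\succeq0$, the second variation (5) has mean at most $\int\tilde z\mu_{\tilde z}$. Restricting that mean to $\Omega$ changes it by $O(h)$. Thus
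$$
\mathbb E\,U(f^+)\le\mathcal E(\tilde z)+\frac h2\int\tilde z\mu_{\tilde z}+Ch^{3/2}.
$$
On the other hand $z=\sqrt{1-h}\,\tilde z$, so (4), (5) and (F3) give
$$
\mathcal E(z)=\mathcal E(\tilde z)+\frac h2\int\tilde z\mu_{\tilde z}+O(h^2).
$$
Letting $\mathcal E(z)$ approach $U(f)$ proves (15).

**Iteration.** Given $n$, define $h$ by $(1-h)^{n/2}=\sigma$, so that $h=O(1/n)$. Let $X_1,\dots,X_n$ be independent copies of $X$, and put
$$
W_k=\sum_{j\le k}\sqrt h\,(1-h)^{(j-1)/2}X_j,\qquad f_k=(1-h)^{-k/2}(f_0-W_k).
$$
Then $f_{k+1}=(f_k-\sqrt hX_{k+1})/\sqrt{1-h}$, and $W_n$ has the law of $\sqrt{1-\sigma^2}\,X$.

Let $\tau$ be the first $k$ with $\|W_k\|_\infty>M$, or $\infty$ if there is none. Lévy's maximal inequality gives $\mathbb P(\tau\le n)\le2\,\mathbb P(\|W_n\|_\infty>M)\le\delta$. For $k<\tau$, the function $f_k$ satisfies (14). Summing (15) gives
$$
\mathbb E\,U(f_{n\wedge\tau})\le U(f_0)+Cnh^{3/2}.
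$$
If $\min f_n\le-m$, the infimum defining $U(f_n)$ is over the empty set, so $U(f_n)=1-4\delta$. This event has probability
$$
p_\sigma=\mathbb P\big(\sqrt{1-\sigma^2}\,X\ge f_0+m\sigma\ \text{somewhere}\big).
$$
Letting $n\to\infty$ gives $(1-4\delta)(p_\sigma-\delta)\le U(f_0)$. Hence $p_\sigma\le U(f_0)+5\delta$. Let $\sigma\downarrow0$ and apply Fatou's lemma. ∎

## 7. Proof of the theorem

Translate $K$ so that it contains the origin, and choose $R_0$ with $K\subset\{|t|\le R_0-5\}$. Fix $u\ge\zeta_{N-1}\ge0$. For $\theta\in[0,1]$ and $\lambda>0$, define on $T$
$$
f_{\theta,\lambda}(t)=u+\lambda\big(1-\cos\min(\operatorname{dist}(t,\theta K),\pi)\big).
$$
This function is $C^{1,1}$, because the squared distance to a convex set is. It equals $u$ on $\theta K$, and $u+2\lambda$ on $\{|t|\ge R_0-1\}$.

**Lemma 8.** *We have $D[f_{\theta,\lambda}]\le\gamma$ and $D[f_{0,\lambda}]\le\zeta_N-\lambda$. As $\lambda\to\infty$,*
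$$\mathcal E(f_{\theta,\lambda})\to\mathrm{EC}_{\theta K}(u)\quad\text{uniformly in }\theta.$$

*Proof.* Write $f=f_{\theta,\lambda}$ and $V_j=V_j(\theta K)$. Let $\Sigma_s$ be the surface at distance $s\in(0,\pi)$ from $\theta K$. It is $C^{1,1}$, with principal curvatures $0\le k_i\le1/s$. On it, $\nabla^2f$ has eigenvalues $\lambda\cos s$ and $\lambda k_i\sin s$. So $A_f\succeq uI$ almost everywhere on $T$, and $D[f]\le\zeta_N-u\le\gamma$ by Lemma 1(d). If $\theta=0$, then $k_i=1/s$. Since $\sin s\ge s\cos s$ on $[0,\pi]$, in that case $A_f\succeq\lambda I$.

For the limit, let $J_z$ be the linear functional on polynomials in $x$ given by $J_z(1)=\Psi(z)$ and $J_z(x^j)=H_{j-1}(z)\varphi(z)$. By (3),
$$
\mathcal E(f)=(2\pi)^{-N/2}\int e^{-|\nabla f|^2/2}\,J_f\big[\det(\nabla^2f+xI)\big].
$$
The set $\theta K$ contributes $V_N\rho_N(u)$. Where the distance is at least $\pi/2$, we have $f\ge\lambda$ and $\nabla^2f=O(\lambda)$, so that region's contribution tends to zero uniformly.

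Let $\omega_k$ be the area of the unit sphere in $\mathbb R^k$. Steiner's formula gives, for $a\ge0$,
$$\int_{\Sigma_s}\prod_i(1+ak_i)=\sum_{j<N}V_j\,\omega_{N-j}(s+a)^{N-j-1}.$$
Therefore, as polynomials in $x$,
$$
\int_{\Sigma_s}\det(\nabla^2f+xI)=(\lambda\cos s+x)\sum_{j<N}V_j\,\omega_{N-j}\,x^j(xs+\lambda\sin s)^{N-j-1}.
$$
In the integral over $0<s<\pi/2$, substitute $s=p/\lambda$. There $|\nabla f|=\lambda\sin s\ge2p/\pi$, so dominated convergence applies. The coefficient of $V_j$, which does not depend on $\theta$, tends to
$$
(2\pi)^{-N/2}J_u(x^j)\,\omega_{N-j}\int_0^\infty p^{N-j-1}e^{-p^2/2}\,dp=\rho_j(u).\qquad∎
$$

**Reduction to a smooth field on $T$.** Fold each coordinate of $T$ onto $[-L/2,L/2]$, and then project to the nearest point of $K$. This map is 1-Lipschitz and fixes $K$. Composing with it extends $X$ to $T$ and preserves (1).

Let $Y_\varepsilon$ be a mollification of this field at radius $\varepsilon<1$. Its standard deviation $v_\varepsilon$ is at least $1-\varepsilon$, and $t\mapsto Y_\varepsilon(t)$ is 1-Lipschitz into $L^2$. With $\eta$ an independent standard normal, the field
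$$
(1-\varepsilon)\,Y_\varepsilon/v_\varepsilon+\sqrt{1-(1-\varepsilon)^2}\;\eta
$$
is smooth, has unit variance, and has gradient covariance $\preceq I$. It converges uniformly to $X$ almost surely. By Fatou's lemma, it suffices to prove (2) for a field as in Proposition 7.

**Choice of constants.** We may assume $\mathrm{EC}_K(u)<1$. Take any $\delta\in(0,1/10)$ with $\mathrm{EC}_K(u)<1-6\delta$. Fix $m,\Lambda,M$ as in Sections 5 and 6.

Since $u\ge\zeta_{N-1}$, all $\rho_j(u)$ with $j\le N$ are nonnegative. So $\mathrm{EC}_{\theta K}(u)\le\mathrm{EC}_K(u)$. By Lemma 8, we can fix $\lambda\ge\zeta_N+1$ so large that every $f_{\theta,\lambda}$ satisfies (13) and
$$
\mathcal E(f_{\theta,\lambda})\le\mathrm{EC}_K(u)+\delta<1-5\delta . \tag{16}
$$
We use Section 5 with $F=u+2\lambda$.

**Growing the region from a point.** Let $\Theta$ be the set of $\theta\in[0,1]$ for which some admissible $y$ satisfies $-m<y<f_{\theta,\lambda}$. By Lemma 8, the choice $y=f_{0,\lambda}-1$ shows that $0\in\Theta$.

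Let $\theta\in\Theta$, with such a $y$. Apply Lemma 5 to $f_{\theta,\lambda}$ with $b=0$, $a_0=0$ and $a_1=\gamma$. Hypothesis (i) holds with $y_*=y+\varepsilon$ for small $\varepsilon$. We find that the largest admissible minorant $z_\theta$ of $f_{\theta,\lambda}$ is $C^{1,1}$, and that
$$\mathcal E(z_\theta)\le\mathcal E(f_{\theta,\lambda}).$$
We have $z_\theta\ge y>-m$, and maximality together with (10) gives $z_\theta\ge\ell+2$. By (16) and (11), $z_\theta>-m+\frac12$.

Hence there is $r'>0$, independent of $\theta$, such that $z_\theta-r'$ is a good member of $\mathcal C_r$ with $\mathcal E(z_\theta-r')\le\mathcal E(z_\theta)+\delta/2$. Proposition 6 now gives a smooth admissible $z$ with
$$
-m<z<f_{\theta,\lambda}-r'/2,\qquad \mathcal E(z)\le\mathrm{EC}_K(u)+2\delta . \tag{17}
$$
So $\Theta$ contains every $\theta'$ with $\|f_{\theta',\lambda}-f_{\theta,\lambda}\|_\infty\le r'/2$. The map $\theta\mapsto f_{\theta,\lambda}$ is Lipschitz, so $\Theta=[0,1]$.

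**Conclusion.** At $\theta=1$, (17) gives $U(f_{1,\lambda})\le\mathrm{EC}_K(u)+2\delta$. Since $f_{1,\lambda}=u$ on $K$, Proposition 7 yields
$$
\mathbb P\Big(\max_KX>u\Big)\le\mathbb P(X>f_{1,\lambda}\text{ somewhere})\le\mathrm{EC}_K(u)+7\delta .
$$
Letting $\delta\downarrow0$ proves the theorem. ∎
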